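\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Qx}[thmx]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

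\title[Non-positive Ricci curvature and pseudoconvexity]{On the Mok--Yau theorem and complete K\"ahler metrics of non-positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mok and Yau proved in 1983 that a bounded domain in $\C^n$ is pseudoconvex if it carries a complete K\"ahler metric whose Ricci curvature is non-positive and bounded from below. We determine how much of the lower bound is needed. In dimension two none of it is: a domain in a Stein surface is Stein if and only if it carries a complete K\"ahler metric of non-positive Ricci curvature. The proof uses $L^2$ extension from a point on complete K\"ahler domains to bound the volume form near a strictly pseudoconcave boundary point, and a Faber--Krahn inequality to show that no such bound can hold. In dimension at least three, the lower bound can be relaxed to $-Ce^{Cd^2}$, where $d$ is the distance from a fixed point. Examples show that the exponent $2$ is optimal and that the domain must then be assumed bounded.
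\end{abstract}
\maketitle

\section{Introduction}

A basic problem in several complex variables is to recognize domains of holomorphy by the K\"ahler metrics they carry. The best-known answer in terms of Ricci curvature is the following theorem of Mok and Yau.

\begin{thmx}[see \cite{MY}]\label{thm:MY}
Let $\Omega$ be a bounded domain in $\C^n$. If $\Omega$ admits a complete K\"ahler metric $\omega$ such that
$$
-C\omega\leq\Ric(\omega)\leq0
$$
for some constant $C$, then $\Omega$ is pseudoconvex.
\end{thmx}

The subject goes back to Grauert \cite{Grauert}, who showed that completeness alone forces pseudoconvexity when the boundary is real-analytic. Ohsawa \cite{Ohsawa} extended this to $C^1$ boundaries, and Diederich and Pflug \cite{DP} to domains that are the interior of their closure. For general domains some further hypothesis is necessary. Indeed, the complement of an analytic set in a Stein manifold is complete K\"ahler \cite{Grauert}, and so is the complement of any closed complete pluripolar set (see \cite{DF} and \cite[Theorem 5.1]{Wang}). Griffiths \cite{Griffiths} and Shiffman \cite{Shiffman} proved that non-positive holomorphic sectional curvature is a sufficient hypothesis. Theorem \ref{thm:MY} is its counterpart for the Ricci curvature. Combined with the existence of complete K\"ahler--Einstein metrics \cite{CY80, MY}, it characterizes bounded domains of holomorphy. Very recently, Ganguly \cite{Ganguly} gave a related characterization of Steinness by complete expanding K\"ahler--Ricci solitons.

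The Griffiths--Shiffman theorem requires neither a lower curvature bound nor a bounded domain. Moreover, every Stein manifold inherits from a proper embedding into $\C^N$ a complete K\"ahler metric with $\Ric\leq0$, and this metric comes with no lower bound. Theorem \ref{thm:MY} therefore leaves the following question, which as far as we know has not been answered for general domains in any dimension $n\geq2$.

\begin{Qx}\label{Q:MY}
Is a domain in $\C^n$, or in a Stein manifold, necessarily Stein if it admits a complete K\"ahler metric with $\Ric\leq0$? If not, what lower bound on the Ricci curvature is needed?
\end{Qx}

It turns out that the answer depends on the dimension. Our first main result settles the case of surfaces.

\begin{theorem}\label{thm:surface}
Let $\Omega$ be a domain in a complex surface $X$. Suppose that $\Omega$ admits a complete K\"ahler metric $\omega$ such that $\Ric(\omega)\leq\theta$ on $\Omega$, where $\theta$ is a continuous real $(1,1)$-form on $X$. Then $\Omega$ is locally pseudoconvex in $X$.

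In particular, a domain in a Stein surface is Stein if and only if it admits a complete K\"ahler metric of non-positive Ricci curvature.
\end{theorem}

No assumption is made on the boundary of $\Omega$, and $\Omega$ need not be relatively compact. The curvature condition cannot be replaced by $\Ric(\omega)\leq\varepsilon\omega$, nor by negativity of the scalar curvature (see Remark \ref{rmk:sharp-surface}).

Let us outline the proof. If $\Omega$ is not locally pseudoconvex, then its complement is locally contained in a strictly pseudoconvex set that it touches at some point $p$. We call $p$ a \emph{strictly pseudoconcave} boundary point (see Definition \ref{def:concave}). For $\theta=0$, the hypothesis says that the logarithm of the volume density of $\omega$ is plurisubharmonic (psh for short). The maximum principle on analytic discs bounds this function on one side of a hypersurface through $p$, but we need a bound on both sides.

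We obtain it by the method that Chen, Wu and Wang \cite{CWW} and Wang \cite{Wang} developed for removing pluripolar singularities of psh functions. On a complete K\"ahler domain, Ohsawa--Takegoshi extension from a single point dominates a psh function by holomorphic functions with controlled $L^2$ norms, and these obey the Hartogs theorem. The classical extension theorem would not do here, since the domain to which we apply it is not pseudoconvex. The resulting bound contradicts the following result, which holds in every dimension and involves no curvature.

\begin{theorem}\label{thm:volume}
Let $\omega=\ii\sum g_{j\bar k}\,{\rm d}z_j\wedge{\rm d}\bar z_k$ be a complete K\"ahler metric on a domain $\Omega\subset\C^n$, and let $p$ be a strictly pseudoconcave boundary point of $\Omega$. Then
$$
\int_{\Omega\cap N}\log^q\big(e+\det(g_{j\bar k})\big)\,\omega^n=\infty
$$
for every neighborhood $N$ of $p$ and every $q>n$.
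\end{theorem}

The conclusion fails for $q=n$ (see Remark \ref{rmk:sharp-volume}). To prove Theorem \ref{thm:volume}, we derive a Faber--Krahn inequality from an auxiliary Monge--Amp\`ere equation. This device is borrowed from the work of Guo, Phong, Song and Sturm \cite{GPSS1, GPSS2} on diameter and Sobolev estimates for compact K\"ahler manifolds. In our local setting the metric may be very small in some directions, so that Euclidean cut-off functions are of no use. We localize instead with the pluriharmonic function provided by the geometry at $p$.

We turn next to higher dimensions. Let $\B^n$ be the unit ball in $\C^n$, let $\D$ be the unit disc, and let $d_\omega$ denote the $\omega$-distance from a fixed point.

\begin{theorem}\label{thm:higher}
Let $n\geq3$.
\begin{enumerate}[leftmargin=2pc, label={\rm(\roman*)}]
\item A bounded domain in $\C^n$ is pseudoconvex if it admits a complete K\"ahler metric $\omega$ such that, for some constant $C$,
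$$
-Ce^{Cd_\omega^2}\,\omega\leq\Ric(\omega)\leq0 .
$$
\item For every $\varepsilon>0$, the bounded non-pseudoconvex domain $(\B^2\setminus\{0\})\times\D^{n-2}$ admits a complete K\"ahler metric $\omega$ such that, for some constant $C$,
$$
-Ce^{d_\omega^{2+\varepsilon}}\omega\leq\Ric(\omega)\leq0 .
$$
\item The unbounded non-pseudoconvex domain $(\B^2\setminus\{0\})\times\C\times\D^{n-3}$ admits a complete K\"ahler metric $\omega$ with $-4\omega\leq\Ric(\omega)\leq0$.
\end{enumerate}
\end{theorem}

Theorems \ref{thm:surface} and \ref{thm:higher} together answer Question \ref{Q:MY}. A criterion without lower bounds does survive in all dimensions, in terms of the $2$-Ricci curvature studied by Ni \cite{Ni}. One writes $\Ric_2\leq0$ if
$$
R(\xi,\bar\xi,\xi,\bar\xi)+R(\xi,\bar\xi,\eta,\bar\eta)\leq0
$$
for all orthonormal pairs $\xi,\eta$ of $(1,0)$-vectors, where $R$ is the curvature tensor.

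\begin{corollary}\label{cor:Ric2}
A domain in a Stein manifold of dimension $\geq2$ is Stein if and only if it admits a complete K\"ahler metric with $\Ric_2\leq0$.
\end{corollary}

The metric in Theorem \ref{thm:higher}(iii) is not Einstein, and we do not know the answer to the following question.

\begin{question}
Is a domain in $\C^n$, $n\geq3$, pseudoconvex if it admits a complete Ricci-flat K\"ahler metric?
\end{question}

Section \ref{sect:prelim} contains the definitions and the results that we quote. Theorem \ref{thm:volume} is proved in Section \ref{sect:volume}. In Section \ref{sect:surface} we combine it with $L^2$ extension to obtain Theorem \ref{thm:surface} and Corollary \ref{cor:Ric2}. Section \ref{sect:higher} is devoted to Theorem \ref{thm:higher}.

\section{Preliminaries}\label{sect:prelim}

Throughout, $n\geq2$. In local coordinates we put $\beta=\ddb|z|^2$. For a K\"ahler metric $\omega$ we write
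$$
f_\omega=\frac{\omega^n}{\beta^n}=\det(g_{j\bar k}),\qquad \Ric(\omega)=-\ddb\log f_\omega,\qquad \Delta_\omega={\rm tr}_\omega\,\ddb .
$$
Since $\omega$ is closed, we have
\begin{equation}\label{eq:parts}
\int u\,\Delta_\omega v\;\omega^n=-\int\re\langle\partial u,\partial v\rangle_\omega\,\omega^n
\end{equation}
for real $u,v$, with $v$ smooth and $u$ Lipschitz with compact support. The letter $C$ denotes positive constants that may change from line to line.

\subsection{Relative completeness}
We need a version of completeness that survives localization and slicing.

\begin{definition}\label{def:complete}
Let $\Omega$ be an open subset of a complex manifold $U$. A K\"ahler metric $\omega$ on $\Omega$ is \emph{complete relative to $U$} if there is a smooth function $\rho\colon\Omega\to[0,\infty)$ with $|\partial\rho|_\omega\leq1$ such that $K\cap\{\rho\leq R\}$ is compact for every compact set $K\subset U$ and every $R$.
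\end{definition}

A complete metric on a domain has this property: one takes for $\rho$ a smoothed multiple of the distance function. The property is preserved when $\Omega$ is replaced by one of its components. It is also preserved when $(U,\Omega)$ is replaced by $(S,\Omega\cap S)$, where $S$ is an open subset or a locally closed complex submanifold of $U$.

If $\omega$ is complete relative to $U$ and $\omega_U$ is a complete K\"ahler metric on $U$, then $\omega+\omega_U$ is complete on each component of $\Omega$. Indeed, a curve of finite length stays in one of the compact sets $K\cap\{\rho\leq R\}$.

\subsection{Strictly pseudoconcave boundary points}\label{subsect:concave}

\begin{definition}\label{def:concave}
Let $\Omega$ be an open subset of a complex manifold. A point $p\in\partial\Omega$ is \emph{strictly pseudoconcave} if there is a smooth strictly psh function $\varphi$ on a neighborhood of $p$ such that $\varphi(p)=0$, ${\rm d}\varphi(p)\neq0$ and $\{\varphi>0\}\subset\Omega$.
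\end{definition}

In coordinates centered at such a point, Taylor's formula gives $\varphi=\re P+L+o(|z|^2)$. Here $P$ is a holomorphic polynomial with $P(0)=0$ and ${\rm d}P(0)\neq0$, and $L$ is a positive definite Hermitian form. Taking $P$ as the first coordinate and then dilating, we get coordinates $z=(z_1,z')$ on a ball $B_0$ centered at $p=0$ in which
\begin{equation}\label{eq:normal}
0\notin\Omega\qquad\text{and}\qquad B_0\cap\{\re z_1>-|z|^2\}\subset\Omega .
\end{equation}

The following lemma is a form of a well-known fact (compare \cite{Slodkowski}). We include the proof because we need this precise statement.

\begin{lemma}\label{lem:concave}
Let $W\subset\C^n$ be a bounded open set that is not pseudoconvex. Then there is a two-dimensional complex affine plane $\Pi$ such that $W\cap\Pi$, as an open subset of $\Pi$, has a strictly pseudoconcave boundary point $p$. If $W$ is contained in an open ball $B$, then $p\in B$.
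\end{lemma}

\begin{proof}
For a unit vector $v$ and $x\in W$, let $\delta_v(x)$ be the radius of the largest open disc in $W\cap(x+\C v)$ centered at $x$. The continuous function
$$
-\log{\rm dist}(\cdot,\partial W)=\sup_v\,(-\log\delta_v)
$$
is not psh. Hence one of the upper semicontinuous functions $-\log\delta_v$ is not psh. By \cite[Theorem 1.6.3]{Hormander}, there are a disc $\{a+\lambda b:|\lambda|\leq1\}\subset W$ and a polynomial $P$ such that
$$
-\log\delta_v(a+\lambda b)\leq\re P(\lambda)
$$
holds for $|\lambda|=1$ but fails at some point with $|\lambda|<1$. The vectors $b$ and $v$ are linearly independent, because $-\log\delta_v$ is subharmonic on lines parallel to $v$. Therefore
$$
(\lambda,\tau)\mapsto a+\lambda b+\tau e^{-P(\lambda)}v
$$
maps $\C^2$ biholomorphically onto a plane $\Pi$.

Let $Z$ be the compact set of points of the closed unit bidisc whose image is not in $W$. It does not meet $\{\tau=0\}$. The function $-\log|\tau|$ has a positive maximum on $Z$ and vanishes at the points of $Z$ on the boundary of the bidisc. For small $\varepsilon\in(0,1/2)$, the maximum over $Z$ of the strictly psh function
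$$
\varphi=-\log|\tau|+\varepsilon(|\lambda|^2+|\tau|^2)
$$
is therefore attained at a point $p$ of the open bidisc. Since $\partial\varphi/\partial\tau\neq0$ at $p$, the function $\varphi-\varphi(p)$ is as required in Definition \ref{def:concave}.

Finally, suppose $W\subset B$ and $p\notin B$. Then some complex line in $\Pi$ through $p$ misses the convex set $B$. The restriction of $\varphi$ to this line has a local maximum at $p$, which is impossible.
\end{proof}

\subsection{Three analytic tools}
The first tool is the extension theorem of Chen, Wu and Wang. Its generalization to domains in Stein manifolds is \cite[Theorems 1.1 and 4.3]{Wang}.

\begin{theorem}[see {\cite[Theorem 1.3]{CWW}}]\label{thm:OT}
Let $G\subset\C^n$ be a bounded domain admitting a complete K\"ahler metric. There is a constant $C_G$ with the following property. For every psh function $\psi$ on $G$ and every $x\in G$ with $\psi(x)>-\infty$, there is a holomorphic function $h$ on $G$ such that
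$$
|h(x)|^2=e^{\psi(x)}\qquad\text{and}\qquad\int_G|h|^2e^{-\psi}\beta^n\leq C_G .
$$
\end{theorem}

The second combines the existence theorem of Caffarelli, Kohn, Nirenberg and Spruck with Ko{\l}odziej's uniform estimate.

\begin{theorem}[see \cite{CKNS} and {\cite[Section 2.5]{Kolodziej}}]\label{thm:MA}
For every $q>n$ there is a constant $C_0=C_0(n,q)$ with the following property. If $H$ is a smooth positive function on $\overline{\B^n}$ with
$$
\int_{\B^n}H\log^q(e+H)\,\beta^n\leq1,
$$
then there is a psh function $v$, smooth on $\overline{\B^n}$, such that $(\ddb v)^n=H\beta^n$ and $-C_0\leq v\leq0$.
\end{theorem}

The third is the Cheng--Yau gradient estimate, which is needed only in Section \ref{sect:higher}.

\begin{theorem}[see \cite{CY75}]\label{thm:gradient}
Let $h$ be a positive harmonic function on the unit geodesic ball about a point $x$ of a complete Riemannian manifold. If the Ricci curvature is at least $-K$ on this ball, with $K\geq0$, then $|\nabla h|(x)\leq C(1+\sqrt K)\,h(x)$, where $C$ depends only on the dimension.
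\end{theorem}

\section{Volume forms near a strictly pseudoconcave point}\label{sect:volume}

This section proves Theorem \ref{thm:volume} in the following local form.

\begin{theorem}\label{thm:volume-local}
Let $\Omega\subset U\subset\C^n$ be open sets, and let $\omega$ be a K\"ahler metric on $\Omega$ that is complete relative to $U$. If $p\in U$ is a strictly pseudoconcave boundary point of $\Omega$, then
$$
\int_{\Omega\cap N}\log^q(e+f_\omega)\,\omega^n=\infty
$$
for every neighborhood $N$ of $p$ and every $q>n$.
\end{theorem}

We start with a Faber--Krahn inequality. It requires no completeness, and no information on the individual eigenvalues of the metric.

\begin{lemma}\label{lem:FK}
Let $\omega$ be a K\"ahler metric on an open set $W\subset\B^n$, and suppose that
$$
M:=\int_W\log^q(e+f_\omega)\,\omega^n<\infty
$$
for some $q>n$. Then there are constants $C,\delta>0$ such that every real Lipschitz function $u$ with compact support in $W$ satisfies
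\begin{equation}\label{eq:FK}
\int_Wu^2\,\omega^n\leq C\Big(\int_{\{u\neq0\}}\omega^n\Big)^{\delta}\int_W|\partial u|^2_\omega\,\omega^n .
\end{equation}
\end{lemma}

\begin{proof}
Let $A\subset W$ be a non-empty open set, and put $V=\int_A\omega^n$, so that $0<V\leq M$. It suffices to prove \eqref{eq:FK}, with $V^\delta$ on the right-hand side, for functions with compact support in $A$. Indeed, the general case follows by taking $A=\{u\neq0\}$, applying this to $(|u|-\tau)_+$ and letting $\tau\to0$.

Fix $q'\in(n,q)$ and set $\gamma=1-q'/q$. Choose a smooth function $0\leq\chi\leq1$ with compact support in $A$ that equals $1$ on the support of $u$. For $a>0$, extend $H_0=a\chi f_\omega$ by zero to $\overline{\B^n}$. On $A$ we have
$$
\log(e+H_0)\leq\log(e+a)+\log(e+f_\omega)\leq2\log(e+a)\log(e+f_\omega).
$$
H\"older's inequality for the measure $\omega^n$ now gives
$$
\int_{\B^n}H_0\log^{q'}(e+H_0)\,\beta^n\leq C(a+a^2)\int_A\log^{q'}(e+f_\omega)\,\omega^n\leq C(a+a^2)M^{q'/q}V^\gamma .
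$$
We take $a=cV^{-\gamma/2}$. Since $V\leq M$, the right-hand side is at most $1/2$ if $c=c(q,q',M)>0$ is small enough.

Apply Theorem \ref{thm:MA}, with exponent $q'$, to the sum $H$ of $H_0$ and a small positive constant. Let $v$ be the resulting function. By the inequality between the arithmetic and geometric means,
$$
\Delta_\omega v\geq n\,(H/f_\omega)^{1/n}\geq n\,a^{1/n}
$$
on the support of $u$. The function $w=1-v$ satisfies $1\leq w\leq1+C_0$. Hence \eqref{eq:parts} yields
\begin{align*}
\frac{n\,a^{1/n}}{1+C_0}\int_Wu^2\,\omega^n
&\leq-\int_W\frac{u^2}{w}\,\Delta_\omega w\;\omega^n\\
&=\int_W\Big(\frac{2u}{w}\re\langle\partial u,\partial w\rangle_\omega-\frac{u^2}{w^2}|\partial w|_\omega^2\Big)\omega^n
\leq\int_W|\partial u|^2_\omega\,\omega^n .
\end{align*}
This is the desired inequality, with $\delta=\gamma/(2n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume-local}]
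Suppose that the integral is finite for some $N$ and $q$. A holomorphic change of coordinates multiplies $f_\omega$ by a factor that is bounded above and away from zero near $p$. We may therefore assume that $p=0$ and that \eqref{eq:normal} holds. Choose $r\in(0,1/2)$ such that the ball $\{|z|\leq2r\}$ lies in $B_0\cap N\cap U$. Then Lemma \ref{lem:FK} applies on
$$
W=\Omega\cap\{|z|<2r\}.
$$

Let $\rho$ be as in Definition \ref{def:complete}, and put $\varepsilon=r^2/2$. For $0<s\leq\varepsilon$ and $R>0$, set
$$
A(s,R)=\{z\in W:\re z_1>-s,\ \rho(z)>R\},\qquad V(s,R)=\int_{A(s,R)}\omega^n .
$$
Since $W$ has finite volume, $V(\varepsilon,R)\to0$ as $R\to\infty$. On the other hand, the points $(t,0)$ with $t>0$ small lie in $W$, and $\rho(t,0)\to\infty$ as $t\to0$ because $0\notin\Omega$. Consequently
\begin{equation}\label{eq:positive}
V(s,R)>0\qquad\text{for all }s\text{ and }R .
\end{equation}

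By \eqref{eq:normal}, the compact set $\{r\leq|z|\leq2r,\ \re z_1\geq-\varepsilon\}$ is contained in $\Omega$. Let $R_0$ be the maximum of $\rho$ on it. Then
\begin{equation}\label{eq:inside}
A(s,R)\subset\{|z|<r\}\qquad\text{for }R\geq R_0 .
\end{equation}

Now let $0<s'<s\leq\varepsilon$ and $R_0\leq R<R'<k$. Put $\ell=\re z_1+s$ and
$$
\zeta=\min\Big\{1,\ \frac{(\rho-R)_+}{R'-R},\ \Big(1-\frac{\rho-k}{R'-R}\Big)_+\Big\}.
$$
Thus $\zeta=1$ on $\{R'\leq\rho\leq k\}$, and $|\partial\zeta|_\omega\leq(R'-R)^{-1}$ almost everywhere. The function $u=\ell_+\zeta$ on $W$ vanishes outside $A(s,R)$. By \eqref{eq:inside}, its support lies in $\{|z|\leq r\}\cap\{\rho\leq k+R'-R\}$, which is a compact subset of $W$.

Since $\ell$ is pluriharmonic, \eqref{eq:parts} gives
$$
\int_W\re\langle\partial(\ell_+\zeta^2),\partial\ell\rangle_\omega\,\omega^n=0 .
$$
Expanding $|\partial u|_\omega^2$ and using this identity, we find
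$$
\int_W|\partial u|_\omega^2\,\omega^n=\int_W\ell_+^2\,|\partial\zeta|_\omega^2\,\omega^n\leq\frac{V(s,R)}{(R'-R)^2},
$$
because $\ell\leq1$ on $A(s,R)$. Moreover, $u\geq s-s'$ on $A(s',R')\cap\{\rho\leq k\}$. Applying \eqref{eq:FK} and letting $k\to\infty$, we obtain
\begin{equation}\label{eq:DeGiorgi}
V(s',R')\leq\frac{C}{(s-s')^2(R'-R)^2}\,V(s,R)^{1+\delta}.
\end{equation}

We conclude by De Giorgi's iteration. For $R\geq R_0$ and $j\geq0$, set
$$
V_j=V\big((1+2^{-j})\varepsilon/2,\ R+2-2^{1-j}\big).
$$
By \eqref{eq:DeGiorgi}, we have $V_{j+1}\leq C_1 16^jV_j^{1+\delta}$, with $C_1$ independent of $j$ and $R$. Choose $R$ so large that $V_0=V(\varepsilon,R)$ satisfies $C_1V_0^\delta\leq16^{-1/\delta}$. Induction then gives $V_j\leq16^{-j/\delta}V_0$ for all $j$. Hence $V(\varepsilon/2,R+2)=0$, contradicting \eqref{eq:positive}.
\end{proof}

\begin{remark}\label{rmk:sharp-volume}
The condition $q>n$ is sharp. Put $t=\log|z|^2$ and $s=-t$. The eigenvalues of $\omega=\ddb u(t)$ with respect to $\beta$ are $u'/|z|^2$, with multiplicity $n-1$, and $u''/|z|^2$. Take $u=1/\log s$ on the punctured ball $\{e<s<\infty\}$, so that
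$$
u'=\frac1{s\log^2s},\qquad u''=\frac{\log s+2}{s^2\log^3s}.
$$
The function $\rho=\log\log s$ shows that $\omega$ is complete relative to the full ball. Since $\log(e+f_\omega)\leq Cs$, we have
$$
\int\log^n(e+f_\omega)\,\omega^n\leq C\int_e^\infty s^n(u')^{n-1}u''\,{\rm d}s\leq C\int_e^\infty\frac{{\rm d}s}{s\log^{2n}s}<\infty .
$$
Adding a complete K\"ahler metric of the full ball gives a complete metric on the punctured ball that is comparable to $\omega$ near the origin.
\end{remark}

\section{$L^2$ extension and pseudoconvexity in dimension two}\label{sect:surface}

Let $\Omega$ be an open subset of a complex manifold, with a strictly pseudoconcave boundary point $p$. Fix coordinates as in \eqref{eq:normal}, and choose $r_0\in(0,1)$ so small that
$$
D=\{|z_1|<r_0^2/4\}\times\{|z'|<r_0\}
$$
is relatively compact in $B_0$. The subset $D^+=D\cap\{\re z_1>-|z|^2\}$ of $\Omega$ is connected, since each of its points can be moved within $D^+$ into the convex set $D\cap\{\re z_1>0\}$ by increasing $\re z_1$.

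Let $G$ be the component of $\Omega\cap D$ containing $D^+$. Then $0$ is a strictly pseudoconcave boundary point of $G$. The next proposition is proved along the lines of \cite[Theorem 1.2]{CWW} and \cite[Theorem 1.2]{Wang}. The only difference is that we assume nothing about the size of $D\setminus G$.

\begin{proposition}\label{prop:bound}
If $G$ admits a complete K\"ahler metric, then every psh function $\psi$ on $G$ is bounded above on $G\cap N$ for some neighborhood $N$ of $0$.
\end{proposition}

\begin{proof}
Every point of $D\setminus D^+$ satisfies $|z'|^2\leq-\re z_1<r_0^2/4$. Hence $G$ contains the Hartogs figure
$$
\big(D\cap\{|z'|>r_0/2\}\big)\cup\big(D\cap\{\re z_1>0\}\big).
$$
A holomorphic function $h$ on $G$ extends holomorphically from this figure to $D$. The extension agrees with $h$ on all of $G$, because $G$ is connected. Put
$$
N=\{|z_1|<r_0^2/8,\ |z'|<3r_0/4\},\qquad\Sigma=\{|z_1|\leq r_0^2/8,\ |z'|=3r_0/4\},
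$$
and fix an open set $G'$ with $\Sigma\subset G'\subset\subset G$. The maximum principle in the variable $z'$ and the mean value inequality give
\begin{equation}\label{eq:Hartogs}
\sup_{G\cap N}|h|^2\leq\max_\Sigma|h|^2\leq C\int_{G'}|h|^2\beta^n\leq C\sup_{G'}e^{\psi}\int_G|h|^2e^{-\psi}\beta^n,
\end{equation}
where $C$ does not depend on $h$.

Given $x\in G\cap N$ with $\psi(x)>-\infty$, we apply \eqref{eq:Hartogs} to the function $h$ furnished by Theorem \ref{thm:OT}. This gives
$$
e^{\psi(x)}=|h(x)|^2\leq C\,C_G\sup_{G'}e^\psi .
$$
The right-hand side is finite and independent of $x$.
\end{proof}

Combining this with the result of Section \ref{sect:volume}, we obtain a statement valid in every dimension.

\begin{theorem}\label{thm:no-concave}
Let $\Omega$ be an open subset of a complex manifold $U$ of dimension $n\geq2$. Let $\omega$ be a K\"ahler metric on $\Omega$ that is complete relative to $U$. If $\Ric(\omega)\leq\theta$ on $\Omega$ for some continuous real $(1,1)$-form $\theta$ on $U$, then $\Omega$ has no strictly pseudoconcave boundary point in $U$.
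\end{theorem}

\begin{proof}
Suppose that there is such a point, and define $D$ and $G$ as above. The restriction of $\omega$ to $G$ is complete relative to $D$. Since the convex domain $D$ carries a complete K\"ahler metric, so does $G$.

Choose $C$ with $\theta\leq C\beta$ on $D$. Then $\psi=\log f_\omega+C|z|^2$ is psh on $G$. By Proposition \ref{prop:bound}, $f_\omega$ is bounded on $G\cap N$ for some neighborhood $N\subset D$ of $0$. It follows that
$$
\int_{G\cap N}\log^{n+1}(e+f_\omega)\,\omega^n=\int_{G\cap N}f_\omega\log^{n+1}(e+f_\omega)\,\beta^n<\infty .
$$
This contradicts Theorem \ref{thm:volume-local}, applied to $G\subset D$.
\end{proof}

For example, let $K$ be a non-empty compact subset of a domain $\Omega\subset\C^n$. A point of $K$ farthest from a fixed point outside $K$ is a strictly pseudoconcave boundary point of $\Omega\setminus K$. So $\Omega\setminus K$ never carries a complete K\"ahler metric with $\Ric\leq0$. By contrast, it does carry complete K\"ahler metrics when $\Omega$ is pseudoconvex and $K$ is complete pluripolar \cite[Theorem 5.1]{Wang}.

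\begin{proof}[Proof of Theorem \ref{thm:surface}]
Let $B$ be a ball that is relatively compact in a coordinate chart of $X$. If $\Omega\cap B$ were not pseudoconvex, then Lemma \ref{lem:concave}, in which now $\Pi=\C^2$, would give a strictly pseudoconcave boundary point of $\Omega$ in $B$. Theorem \ref{thm:no-concave} excludes this, so $\Omega$ is locally pseudoconvex.

If $X$ is Stein, it follows from the Docquier--Grauert theorem \cite{DG} that $\Omega$ is Stein. Conversely, a Stein manifold embeds properly into some $\C^N$. The induced metric is complete, and by the Gauss equation its holomorphic bisectional curvature is non-positive. In particular, its Ricci curvature is non-positive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Ric2}]
The metric induced by a proper embedding into $\C^N$ also satisfies $\Ric_2\leq0$, which proves one implication.

For the other, let $\omega$ be a complete K\"ahler metric on $\Omega$ with $\Ric_2\leq0$, and suppose that $\Omega$ is not Stein. By \cite{DG}, there is a coordinate ball $B$ such that $\Omega\cap B$ is not pseudoconvex. Lemma \ref{lem:concave} gives a plane $\Pi$ such that $\Omega\cap S$ has a strictly pseudoconcave boundary point in the surface $S=B\cap\Pi$. The metric induced on $\Omega\cap S$ is complete relative to $S$. Bisectional curvature does not increase on passing to a complex submanifold, so this metric has non-positive Ricci curvature. This contradicts Theorem \ref{thm:no-concave}.
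\end{proof}

\begin{remark}\label{rmk:sharp-surface}
The punctured ball $\B^2\setminus\{0\}$ shows that the hypotheses of Theorem \ref{thm:surface} cannot be relaxed in the obvious ways. Again let $t=\log|z|^2=-s$.
\begin{enumerate}[leftmargin=2pc, label={\rm(\roman*)}]
\item For $c>0$, the Poincar\'e-type metric $\omega=\ddb(ct-\log s)$ is complete, and $f_\omega=e^{-2t}(1+cs)s^{-3}$. The eigenvalues of $\Ric(\omega)$ with respect to $\omega$ are
$$
\frac{2+c/(1+cs)-3/s}{c+1/s}\in\Big[-3,\frac2c\Big]
\qquad\text{and}\qquad
-3+\frac{c^2s^2}{(1+cs)^2}\in[-3,-2].
$$
For large $c$, the scalar curvature is thus bounded above by a negative constant, and $-3\omega\leq\Ric(\omega)\leq\varepsilon\omega$ with $\varepsilon$ as small as we wish.
\item The Hermitian metric $s^{-2}\ii\partial t\wedge\dbar t+s^2|z|^4\ddb t$ is complete and has determinant $1$. So the K\"ahler condition cannot be dropped when $\Ric$ is read as the first Chern--Ricci form.
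\end{enumerate}
\end{remark}

\section{Proof of Theorem \ref{thm:higher}}\label{sect:higher}

For part (i) we argue on analytic discs, as is usual for Theorem \ref{thm:MY}. The additional ingredient is Trudinger's inequality, which accounts for the exponent $2$.

\begin{proof}[Proof of Theorem \ref{thm:higher}{\rm(i)}]
Suppose that the domain $\Omega$ is not pseudoconvex. We apply Lemma \ref{lem:concave} and choose coordinates as in \eqref{eq:normal} near the resulting point of the plane $\Pi$. Setting the first coordinate equal to $t\in[0,t_0]$, for a small $t_0>0$, we obtain a smooth family of holomorphic discs
$$
\gamma_t\colon\{|\lambda|\leq r\}\to\C^n .
$$
They satisfy $\gamma_t(\lambda)\in\Omega$ for $(t,\lambda)\neq(0,0)$, and $\gamma_0(0)\notin\Omega$. In particular, their boundaries sweep out a compact cylinder in $\Omega$.

Since $\log f_\omega$ is psh, the maximum principle bounds $f_\omega\circ\gamma_t$ uniformly for $t>0$. By Stokes' theorem, the $\omega$-areas of $\gamma_t$ and $\gamma_{t_0}$ differ by the integral of $\omega$ over a part of the cylinder. So these areas are also bounded for $t>0$. Write $\gamma_0^*\omega=m\,\ii{\rm d}\lambda\wedge{\rm d}\bar\lambda$ on the punctured disc. Letting $t\to0$ and using Fatou's lemma, we get
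\begin{equation}\label{eq:disc}
f_\omega\circ\gamma_0\leq C\qquad\text{and}\qquad m\in L^1 .
\end{equation}

The function $u=d_\omega\circ\gamma_0$ is locally Lipschitz on the punctured disc, and $|\nabla u|^2\leq Cm$ almost everywhere. By completeness, $u(\lambda)\to\infty$ as $\lambda\to0$. For large $k$, the truncations $\min\{u,k\}$ are Lipschitz on the full disc, have the same boundary values, and have bounded Dirichlet integrals. Hence $u\in W^{1,2}$ on the full disc.

For large $k$, the function $(u-k)_+$ belongs to $W^{1,2}_0$, and its Dirichlet integral tends to $0$ as $k\to\infty$. Since $u^2\leq2k^2+2(u-k)_+^2$, Trudinger's inequality \cite[Theorem 7.15]{GT} shows that
\begin{equation}\label{eq:Trudinger}
e^{au^2}\in L^1\qquad\text{for every }a>0 .
\end{equation}

Next, let $z_1,\dots,z_n$ be the standard coordinates of $\C^n$. The functions $\re z_j$ and $\im z_j$ are bounded and $\omega$-harmonic on $\Omega$, and they become positive after adding a constant. Theorem \ref{thm:gradient} and the lower bound on the Ricci curvature give
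$$
{\rm tr}_\omega\beta=\sum_j|\partial z_j|_\omega^2\leq Ce^{Cd_\omega^2}.
$$
Thus every eigenvalue of $\omega$ with respect to $\beta$ is at least $C^{-1}e^{-Cd_\omega^2}$. Along $\gamma_0$, the product of these eigenvalues is bounded by \eqref{eq:disc}. So the largest one is at most $Ce^{Cu^2}$ there, and therefore
$$
|\nabla u|^2\leq Cm\leq Ce^{Cu^2}.
$$
By \eqref{eq:Trudinger}, $\nabla u\in L^4$. Morrey's inequality then implies that $u$ is bounded, a contradiction.
\end{proof}

For parts (ii) and (iii) it is enough to treat $n=3$. Indeed, taking the product with copies of the Poincar\'e disc, normalized by $\Ric=-\omega$, preserves completeness and the stated curvature bounds.

We use coordinates $(z,w)$ with $z\in\B^2\setminus\{0\}$, and write $t=\log|z|^2=-s$ as before. The metric
$$
\omega_P=\ddb(-\log s)=s^{-1}\ddb t+s^{-2}\ii\partial t\wedge\dbar t
$$
is complete on $\B^2\setminus\{0\}$, since the proper function $\log s$ has bounded gradient. In both examples we add to a potential in $z$ a term that makes the $w$-direction collapse at the rate $|z|^4$. This cancels the growth of the volume form required by Theorem \ref{thm:volume} on the slices $\{w={\rm const}\}$.

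\begin{proof}[Proof of Theorem \ref{thm:higher}{\rm(ii)}]
Choose $\kappa\in(0,1)$ with $2/(1-\kappa)<2+\varepsilon$. On $(\B^2\setminus\{0\})\times\D$, define
$$
u(t)=-\log s-s^{1-\kappa},\qquad\sigma=-\log(1-|w|^2),\qquad Y=e^{2t+\sigma},
$$
and let $\omega=\ddb\big(u(t)+Y\big)$. We have
\begin{equation}\label{eq:derivatives}
u'=s^{-1}+(1-\kappa)s^{-\kappa},\qquad u''=s^{-2}+\kappa(1-\kappa)s^{-1-\kappa}.
\end{equation}
With $\omega_{\D}=\ddb\sigma$, it follows that
\begin{equation}\label{eq:lower}
\omega\geq\omega_P+Y\omega_{\D}\geq\omega_P+e^{-2s}\omega_{\D}.
\end{equation}
So $\omega$ is a K\"ahler metric. Along a curve of finite length, \eqref{eq:lower} first confines $z$ to a compact subset of $\B^2\setminus\{0\}$, and then confines $w$ to a compact subset of $\D$. Hence $\omega$ is complete.

By unitary invariance, we may compute $f_\omega$ at a point with $z=(z_1,0)$. In the coframe ${\rm d}z_2/|z|$, ${\rm d}z_1/z_1$, $e^\sigma{\rm d}w$, the matrix of $\omega$ is
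$$
\begin{pmatrix}u'+2Y&0&0\\0&u''+4Y&2Yw\\0&2Y\bar w&Y(1+|w|^2)\end{pmatrix}.
$$
Since $Y=|z|^4e^\sigma$, we obtain
$$
f_\omega=e^{3\sigma}\,(u'+2Y)\,\big((1+|w|^2)u''+4Y\big).
$$
In view of \eqref{eq:derivatives}, this is a finite sum $\sum_je^{\ell_j}$. Each $\ell_j$ is a constant plus a linear combination, with non-negative coefficients, of the four psh functions
\begin{equation}\label{eq:four}
-\log s,\qquad t,\qquad\sigma,\qquad\log(1+|w|^2).
\end{equation}
Therefore $\log f_\omega$ is psh, that is, $\Ric(\omega)\leq0$.

For the lower bound, note that each function $\ell$ in \eqref{eq:four} satisfies
$$
\ddb\ell+\ii\partial\ell\wedge\dbar\ell\leq C\big((1+s^2)\omega_P+\omega_{\D}\big).
$$
The same then holds for each $\ell_j$. Using \eqref{eq:lower}, we deduce that
$$
-\Ric(\omega)\leq\frac{\ddb f_\omega}{f_\omega}\leq\sum_j\big(\ddb\ell_j+\ii\partial\ell_j\wedge\dbar\ell_j\big)\leq Ce^{2s}\omega .
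$$
Finally, $\omega\geq\kappa(1-\kappa)s^{-1-\kappa}\ii\partial s\wedge\dbar s$, so the function $s^{(1-\kappa)/2}$ has bounded gradient. Hence $s\leq C(1+d_\omega)^{2/(1-\kappa)}$. By the choice of $\kappa$, this gives $e^{2s}\leq Ce^{d_\omega^{2+\varepsilon}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:higher}{\rm(iii)}]
On $(\B^2\setminus\{0\})\times\C$, put $Y=|z|^4|w|^2$ and
$$
\omega=\ddb(t-\log s+Y)=\ddb t+\omega_P+\ddb Y .
$$
Where $w\neq0$, we have
$$
\omega=Q\,\ddb t+s^{-2}\ii\partial t\wedge\dbar t+Y\ii\partial\log Y\wedge\dbar\log Y,\qquad Q=1+s^{-1}+2Y .
$$
This gives $f_\omega=s^{-2}Q$, and the formula extends to $w=0$ by continuity. The semi-positive form $\omega$ is thus a K\"ahler metric. Both $\log s$ and $\sqrt{1+Y}$ have bounded gradient, and together they define a proper map to $\mathbb R^2$. Hence $\omega$ is complete.

The three summands of $Q$ have psh logarithms, so
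$$
-\Ric(\omega)=2\omega_P+\ddb\log Q\geq0 .
$$
On the other hand, $\ddb(s^{-1})\leq2s^{-1}\omega_P$ and $Q\geq\max\{1,s^{-1}\}$. Therefore
$$
\ddb\log Q\leq Q^{-1}\ddb Q\leq2\omega_P+2\ddb Y,
$$
and we conclude that $-\Ric(\omega)\leq4\omega_P+2\ddb Y\leq4\omega$.
\end{proof}

\end{document}
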